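\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{SGT}{Spectral Gap Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\G{\Gamma}
\def\cH{\mathcal H}
\def\cN{\mathcal N}
\def\e{\varepsilon}
\def\g{\gamma}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Maps from $\Aut(F_n)$ to mapping class groups]{Hadamard manifolds and homomorphisms from $\Aut(F_n)$ to mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
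We prove that if $n$ is sufficiently large, then every homomorphism from a finite-index subgroup of $\Aut(F_n)$ or $\Out(F_n)$ to the mapping class group of an orientable surface of finite type has finite image. The bound on $n$ does not depend on the surface or on the index. This answers a question of Bridson and Vogtmann in all but finitely many ranks.

The proof rests on a local-to-global principle. There is an integer $k$ such that, for $n\ge k$, an isometric action of $\Aut(F_n)$ on a Hadamard manifold of any dimension has a fixed point as soon as $\Aut(F_k)$ has one.
\end{abstract}

\maketitle

\section{Introduction}

One test of the analogy between $\Aut(F_n)$ and lattices of higher rank is to ask which groups it can map to. Kaimanovich and Masur \cite{KM} and Farb and Masur \cite{FMs} proved that an irreducible lattice of higher rank has only finite images in mapping class groups. Bridson and Vogtmann \cite[Question 16]{BVsurv} asked whether the same is true of $\Aut(F_n)$ for $n\ge4$. We shall prove that it is true in large rank, and that it remains true for subgroups of finite index.

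\begin{theorem}\label{t:main}
There is an integer $n_0$ with the following property. Let $n\ge n_0$, let $\G$ be a subgroup of finite index in $\Aut(F_n)$ or $\Out(F_n)$, and let $S$ be any orientable surface of finite type. Then every homomorphism from $\G$ to the extended mapping class group $\Mod^\pm(S)$ has finite image.
\end{theorem}

Some lower bound on $n$ is necessary, since Bridson \cite[Theorem 7.1]{Brh} constructed homomorphisms with infinite image when $n=3$. We have not computed $n_0$, and the question remains open for $4\le n<n_0$.

Several constraints were known. A homomorphism defined on the whole of $\Aut(F_n)$ has finite image if the target does not contain the symmetric group of degree $n+1$ \cite{BV}. This deals with surfaces whose genus is small in terms of $n$. In arbitrary genus there are no injective homomorphisms \cite{BHT}, and Bridson \cite[Corollary 1.2]{Brh} used actions on CAT$(0)$ spaces to show that powers of Nielsen transformations are sent to roots of multi-twists. The arguments with quasi-cocycles that apply to lattices and to universal lattices \cite{Mi} are not available here, because $\Out(F_n)$ itself has non-elementary actions on hyperbolic spaces \cite{BF}.

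Surface groups have trivial centre, so Theorem \ref{t:main} has the following consequence.

\begin{corollary}
Let $\G$ be as in Theorem \ref{t:main} and let $S$ be closed, orientable and of genus at least $2$. In any extension $1\to\pi_1S\to \widetilde\G\to\G\to1$, the preimage of some finite-index subgroup $\G_0<\G$ splits as $\pi_1S\times\G_0$.
\end{corollary}

Since the genus is unrestricted, the proof requires a fixed point theorem that is insensitive to dimension. In this respect the following result differs from those obtained by Helly-type arguments \cite{Bhelly}. A \emph{Hadamard manifold} is a complete, simply connected Riemannian manifold of non-positive curvature. We regard $\Aut(F_k)$ as a subgroup of $\Aut(F_n)$ in the standard way.

\begin{theorem}\label{t:had}
There is an integer $k$ with the following property. If $n\ge k$ and $\Aut(F_n)$ acts by isometries on a Hadamard manifold so that $\Aut(F_k)$ fixes a point, then $\Aut(F_n)$ fixes a point.
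\end{theorem}

For example, a representation $\Aut(F_n)\to{\rm GL}(d,\mathbb C)$ is unitarisable if its restriction to $\Aut(F_k)$ is, however large $d$ may be. In negative curvature no hypothesis on the subgroup is needed.

\begin{corollary}\label{c:neg}
If $n>2k$ and $\Aut(F_n)$ acts by isometries on a Hadamard manifold $X$ of curvature at most $-1$, then it fixes a point of $X\cup\partial X$.
\end{corollary}

The proof of Theorem \ref{t:main} runs as follows. In Section \ref{s:trivial} we sharpen Bridson's result by showing that powers of Nielsen transformations, and of many other automorphisms, have trivial image. It follows that the image of the automorphism group of a free factor has a large centralizer. We then prove a dichotomy: for a factor of large rank, either this image is virtually trivial or its support is the whole surface. The reason is that a proper subsurface would give rise to an action on the line, and the relevant actions are excluded in Section \ref{s:line}. The dichotomy forces one of six specific subgroups of $\Aut(F_n)$ to have finite image. These subgroups have a uniform Kazhdan constant (Section \ref{s:gap}), and a refinement of Theorem \ref{t:had} (Section \ref{s:had}) then gives a fixed point in the Siegel upper half-space. So the image lies virtually in the Torelli group, which has no infinite subgroup with property (T).

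We rely on the linear spectral gap for $\SAut(F_m)$ established by Kaluba, Kielak and Nowak \cite{KKN}. Several of our methods are borrowed. The use of tangent representations and of the gradient flow in Section \ref{s:had} follows Wang \cite{Wa} and Izeki and Nayatani \cite{IN}; see also \cite{La}. The passage from a local gap to a global one is in the spirit of Knabe \cite{Kn}. The harmonic coordinates of Section \ref{s:line} are a variant of those of Deroin, Kleptsyn, Navas and Parwani \cite{DKNP}. The asymptotic argument in that section is a non-linear counterpart of the proofs of property (T) in large rank given by Nitsche and by Sauer and Schesler; see \cite{SS}, which describes both.

\section{Subgroups of $\Aut(F_n)$ and symmetric families of vectors}

\noindent\emph{Conventions:} $\Aut(F_n)$ acts on the left of $F_n=\la a_1,\dots,a_n\ra$. We write $x\lesssim y$ if $x\le Cy$ for an absolute constant $C$. The letters $I,J,K$ denote subsets of $\{1,\dots,n\}$, and $I+i$ means $I\cup\{i\}$. Any basis element not mentioned in the definition of an automorphism is fixed.

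\smallskip

The Nielsen transformations are $\rho_{ij}:a_i\mapsto a_ia_j$ and $\lambda_{ij}:a_i\mapsto a_ja_i$. Put $\cN_{ij}=\{\rho_{ij}^{\pm1},\lambda_{ij}^{\pm1}\}$. Let $\Sigma_n<W_n$ be the groups of permutations and of signed permutations of the basis. Let $F_I=\la a_i\mid i\in I\ra$ and let $G_I=\SAut(F_I)$ be the group generated by the $\cN_{ij}$ with $i,j\in I$.

For $j\notin I$ and $w\in F_I$, define $R_j(w):a_j\mapsto a_jw$ and $L_j(w):a_j\mapsto w^{-1}a_j$. The maps $R_j$ and $L_j$ are homomorphisms on $F_I$, and they are conjugate under $W_n$. If $\g\in\Aut(F_I)$ and $j,j'\notin I$ are distinct, then
\begin{align}
\g R_j(w)\g^{-1}&=R_j(\g(w)),\label{e:conj}\\
\rho_{j'j}^{-1}R_j(w)\rho_{j'j}&=R_j(w)R_{j'}(w).\label{e:diag}
\end{align}
For $J$ disjoint from $I$, put
\[
\Phi(J,I)=\la G_J,\ R_j(F_I)\mid j\in J\ra .
\]
This group is normalised by $G_I$. If $J$, $\{i\}$, $K$ are disjoint and $|J|,|K|\ge2$, put
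\[
P(J,i,K)=\la G_J,\ G_K,\ \cN_{ji},\ \cN_{ik}\mid j\in J,\ k\in K\ra .
\]
From \eqref{e:conj} we get $R_j(w)=\rho_{ji}^{-1}R_i(w)\rho_{ji}R_i(w)^{-1}$ for $w\in F_K$. Hence
\begin{equation}\label{e:P}
P(J,i,K)=\Phi(J,K+i)\cdot R_i(F_K)\cdot L_i(F_K)\cdot G_K,
\end{equation}
and each factor is normalised by those to its right.

We write $\cH^G$ for the space of $G$-fixed vectors in a unitary representation $\cH$. The following result is proved in \cite[Sections 4 and 5]{KKN}.

\begin{SGT}
There is a constant $\kappa>0$ such that if $|I|$ is sufficiently large, then for every vector $v$ in a unitary representation $\cH$ of $G_I$,
\[
\sum_{i\ne j\in I}\ \sum_{s\in\cN_{ij}}\|sv-v\|^2\ \ge\ \kappa\,|I|\,\dist(v,\cH^{G_I})^2 .
\]
In particular $G_I$ has property {\rm (T)}.
\end{SGT}

The next lemma will be applied in two different geometries. The count on which it is based also appears in \cite{KKN} and \cite{SS}.

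\begin{lemma}\label{l:sym}
Let $n\ge4$ and let $g_{ij}$ $(1\le i\neq j\le n)$ be vectors of norm at most $1$ in a real Hilbert space. Suppose that their inner products are invariant under permutations of the indices, that $\la g_{12},g_{34}\ra\ge0$, and that $\|\sum g_{ij}\|\le1$. Then
\begin{enumerate}
\item $\la g_{12},g_{34}\ra\lesssim 1/n$;
\item $\|\sum_{i\ne j\in K}g_{ij}\|\lesssim|K|$ for every $K$;
\item $\|\avg_{k\in K}g_{ik}+\avg_{j\in J}g_{ji}\|^2\lesssim1/m$ if $i\notin J\cup K$ and $|J|,|K|\ge m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $e_{ij}=g_{ij}+g_{ji}$, and let $x=\|e_{12}\|^2$, $y=\la e_{12},e_{13}\ra$ and $z=\la e_{12},e_{34}\ra$. Then $x,|y|\le4$ and $z=4\la g_{12},g_{34}\ra\ge0$. If $|K|=l$ then
\[
\Big\|\sum_{i\ne j\in K}g_{ij}\Big\|^2=\binom l2\Big(x+(l-2)\big(2y+\tfrac12(l-3)z\big)\Big).
\]
The case $l=n$ gives $2y+\frac12(n-3)z\le 1/(n-2)$. This implies (1) and, since $z\ge0$, it implies (2). It also gives $y\lesssim1/n$, so $\|\avg_{j\ne i}e_{ij}\|^2\lesssim1/n$. Now (3) follows from
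\[
\Big\|\avg_{k\in K}g_{ik}-\avg_{k\ne i}g_{ik}\Big\|^2=\big(\|g_{12}\|^2-\la g_{12},g_{13}\ra\big)\Big(\frac1{|K|}-\frac1{n-1}\Big)\le\frac2m
\]
and the corresponding estimate for the $g_{ji}$.
\end{proof}

\section{Automorphisms that must act trivially on surfaces}\label{s:trivial}

Let $S$ be a closed orientable surface of genus at least $2$, and let $\Mod_3(S)$ be the kernel of the action of $\Mod(S)$ on $H_1(S,\Z/3)$. This group is torsion-free. We fix a normal subgroup of finite index $\G\lhd\Aut(F_n)$ and a homomorphism $\phi:\G\to\Mod_3(S)$.

\smallskip
\noindent\emph{Notation:} For $H<\Aut(F_n)$ we write $H^\phi=\phi(H\cap\G)$. For $\g\in\Aut(F_n)$ we write $\phi_\g$ for the homomorphism $x\mapsto\phi(\g^{-1}x\g)$.
\smallskip

If $\Mod(S)$ acts by isometries on $X$, then there is an induced action of $\Aut(F_n)$ on a product of copies of $X$ indexed by $\Aut(F_n)/\G$; see \cite[Section 2.1]{Brh}. The factors are permuted, and $\G$ acts on the factor $\g\G$ through $\phi_\g$.

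The first half of the following proof recovers a consequence of \cite[Proposition 3.2]{Brh}. Like that result, it is a variation on an argument of Gersten \cite{Ge}.

\begin{proposition}\label{p:R}
If $|I|\le n-3$ and $j\notin I$, then $R_j(F_I)^\phi$ and $L_j(F_I)^\phi$ are trivial.
\end{proposition}

\begin{proof}
Since $\phi$ is arbitrary, it is enough to treat $R_j$. Suppose that $\alpha_1=R_j(w)$ lies in $\G$. Choose two further indices $j',j''\notin I$ and put $\alpha_2=R_{j'}(w)$ and $\alpha_3=R_{j''}(w)$. The $\alpha_t$ commute, and by \eqref{e:diag} their seven non-empty products are conjugate in $\Aut(F_n)$.

We use twice the following observation. If the seven non-empty sums of three vectors $v_1,v_2,v_3$ in a Hilbert space have the same length $r$, then $r=0$. Indeed $\la v_s,v_t\ra=-r^2/2$ for $s\ne t$, so $\|v_1+v_2+v_3\|^2=0$.

The action of $\Mod(S)$ on the Weil--Petersson completion of Teichm\"uller space, a complete CAT$(0)$ space, is semisimple, and its elliptic elements are the roots of multi-twists \cite[Theorem A]{Bmcg}. In the induced action, the Flat Torus Theorem \cite[Chapter II.7]{BH} provides a flat on which $\la\alpha_1,\alpha_2,\alpha_3\ra$ acts by translations. The observation applies to the translation vectors, so the $\alpha_t$ are elliptic. After replacing $w$ by a power we may therefore assume that every $\phi_\g(\alpha_t)$ is a multi-twist.

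The exponents of a multi-twist form a vector in $\ell^2$ of the set of isotopy classes of curves. Its length is a conjugacy invariant. It is additive on commuting multi-twists, because their curves do not cross. Let $v_t$ be the direct sum of the vectors of the $\phi_\g(\alpha_t)$, as $\g$ runs over a transversal for $\G$. The observation gives $v_1=0$. Thus $\phi(R_j(w))$ has finite order, and so it is trivial.
\end{proof}

\begin{corollary}\label{c:commute}
If $|I|\le n-3$ and $J\cap I=\emptyset$, then $\Aut(F_I)^\phi$ commutes with $\Phi(J,I)^\phi$.
\end{corollary}

\begin{proof}
Let $N=\bigcap_\g\ker\phi_\g$. This is normal in $\Aut(F_n)$, and it contains $R_j(F_I)\cap\G$ for $j\in J$. If $\delta\in\Aut(F_I)\cap\G$ and $w\in F_I$, then the commutator of $\delta$ and $R_j(w)$ lies in $\G$ and equals $R_j(\delta(w)w^{-1})$. Hence it lies in $N$. Also $\delta$ commutes with $G_J$. So $\delta$ centralizes $\Phi(J,I)$ modulo $N$.
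\end{proof}

\section{A uniform Kazhdan constant}\label{s:gap}

\begin{lemma}\label{l:alpha}
Let $\cH$ be a unitary representation of $G_I$ and let $\Pi$ be the orthogonal projection onto $\cH^{G_I}$. Let $X_a$ $(a\in I)$ be bounded operators such that $X_a$ commutes with $\cN_{bc}$ for $b,c\in I\smallsetminus\{a\}$, and $\pi X_a\pi^{-1}=X_{\pi(a)}$ for even permutations $\pi$ of $I$. Suppose that the operator $\alpha=\Pi X_a$ on $\cH^{G_I}$ is self-adjoint, and that for all $v\in\cH^{G_I}$ and $a\ne b$,
\[
\|X_av\|^2\le5\la\alpha v,v\ra\qquad\text{and}\qquad{\rm Re}\,\la X_av,X_bv\ra\ge\tfrac19\la\alpha v,v\ra .
\]
If $|I|$ exceeds an absolute constant, then $\dist(v,\ker\alpha)^2\le10\la\alpha v,v\ra$ for all $v\in\cH^{G_I}$.
\end{lemma}

\begin{proof}
Let $m=|I|$ and $u=\avg_aX_av$. Then $\Pi u=\alpha v$ and $\|u\|^2\ge\frac{m-1}{9m}\la\alpha v,v\ra$. An element of $\cN_{bc}$ fixes all but two of the vectors $X_av$, so it moves $u$ by at most $4\|X_av\|/m$. The Spectral Gap Theorem gives $\|u-\Pi u\|^2\lesssim\la\alpha v,v\ra/m$. So for large $m$ we have $\|\alpha v\|^2\ge\frac1{10}\la\alpha v,v\ra$. Thus the positive operator $\alpha$ has no spectrum in $(0,\frac1{10})$.
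\end{proof}

\begin{proposition}\label{p:gap}
There is an integer $m_1$ with the following property. Let $P=P(J,i,K)$ with $|J|,|K|\ge m_1$, let $j\in J$ and $k\in K$, and let $v$ be a vector in a unitary representation $\cH$ of $P$. Then $\dist(v,\cH^P)\lesssim\delta$, where
\[
\delta=\dist(v,\cH^{G_J})+\dist(v,\cH^{G_K})+\sum_{s\in\cN_{ji}\cup\,\cN_{ik}}\|sv-v\| .
\]
In particular $P$ has property {\rm (T)}.
\end{proposition}

\begin{proof}
Call a subgroup \emph{controlled} if all of its elements move $v$ by $\lesssim\delta$. This is equivalent to saying that it fixes a vector at distance $\lesssim\delta$ from $v$. It suffices to control the four factors in \eqref{e:P}, and $G_K$ is controlled by definition.

Apply Lemma \ref{l:alpha} with $I=K$ and $X_k=1-\rho_{ik}$. By \eqref{e:conj}, both $\rho_{ik}^{-1}$ and $\rho_{ik'}^{-1}\rho_{ik}$ (for $k'\ne k$) are conjugate to $\rho_{ik}$ under $G_K$. So $\alpha$ is self-adjoint, and for $u\in\cH^{G_K}$ the triangle $u,\rho_{ik}u,\rho_{ik'}u$ is equilateral. Hence
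\[
{\rm Re}\,\la X_ku,X_{k'}u\ra=\tfrac12\|X_ku\|^2=\la\alpha u,u\ra .
\]
The kernel of $\alpha$ is fixed by $R_i(F_K)$, so the lemma, applied to $\Pi v$, shows that $R_i(F_K)$ is controlled. The same argument controls $L_i(F_K)$. The formula preceding \eqref{e:P} then shows that $R_j(F_K)$ is controlled.

Next apply the lemma with $I=J$ and $X_j=Y_j+Z_j$. Here $Y_j$ is the orthogonal projection with kernel $\cH^{R_j(F_K)}$, and $Z_j=(1-\rho_{ji})^*(1-\rho_{ji})$. The first inequality in the hypothesis holds because $0\le X_j\le5$. To check the second, fix $u\in\cH^{G_J}$ and $j'\ne j$. The operators $Y_j,Z_j$ are positive and commute with $Y_{j'},Z_{j'}$, so the mixed terms such as $\la Y_ju,Z_{j'}u\ra$ are non-negative.

Let $Y$ be the projection defined in the same way by the diagonal subgroup $\{R_j(w)R_{j'}(w)\mid w\in F_K\}$. By \eqref{e:diag} we have $\la Yu,u\ra=\la Y_ju,u\ra$. The ranges of $Y_j(1-Y_{j'})$ and $Y_{j'}(1-Y_j)$ are orthogonal, are invariant under the diagonal subgroup, and contain no non-zero vector fixed by it. So $Y\ge Y_j+Y_{j'}-2Y_jY_{j'}$, whence
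\[
\la Y_ju,Y_{j'}u\ra\ge\tfrac12\la Y_ju,u\ra .
\]

The vectors $u_j=(1-\rho_{ji})u$ have a common length $r$ and a common mutual inner product, which is at least $-r^2/(|J|-1)$. So $\|u_j+u_{j'}\|\ge\frac43r$ if $|J|\ge10$. By \eqref{e:diag} we have $\|(1-\rho_{ji}\rho_{j'i})u\|=r$. Therefore
\[
\la Z_ju,Z_{j'}u\ra=\|u_j+u_{j'}-(1-\rho_{ji}\rho_{j'i})u\|^2\ge\tfrac19r^2=\tfrac19\la Z_ju,u\ra .
\]

Thus the lemma applies. Now $\ker\alpha$ is fixed by $\Phi(J,K+i)$, and $\la\alpha\Pi v,\Pi v\ra\lesssim\delta^2$ because $R_j(F_K)$ is controlled. So $\Phi(J,K+i)$ is controlled. The last assertion follows since $G_J$ and $G_K$ have property (T).
\end{proof}

\section{Fixed points in Hadamard manifolds}\label{s:had}

To deal with subgroups of finite index we need a form of Theorem \ref{t:had} in which the subgroup with a fixed point may vary from one factor of a product to another. Say that $P(J,i,K)$ is \emph{$m$-admissible} if $|J|,|K|\in\{m,m+1\}$ and $\rho_{12}$ is one of the generators $\rho_{ji}$ $(j\in J)$ or $\rho_{ik}$ $(k\in K)$.

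\begin{theorem}\label{t:prod}
There is an integer $m_2\ge m_1$ with the following property. Let $\Aut(F_n)$ act by isometries on a finite product of Hadamard manifolds $X=\prod_{\omega\in\Omega}X_\omega$, permuting the factors. Let $P_1,\dots,P_6$ be $m$-admissible subgroups, where $m\ge m_2$. Suppose that $\Omega=\Omega_1\cup\dots\cup\Omega_6$, where $P_t$ preserves $\Omega_t$ and fixes a point of $\prod_{\omega\in\Omega_t}X_\omega$. Then $\Aut(F_n)$ fixes a point of $X$.
\end{theorem}

\begin{proof}
Consider the smooth convex functions
\[
f_{ij}(x)=\sum_{s\in\cN_{ij}}d(x,sx)^2\qquad\text{and}\qquad \mathcal E=\sum_{i\ne j}f_{ij}.
\]
Let $x$ be a point fixed by $W_n$, and let $f$ be the common value of the $f_{ij}(x)$. We claim that $\|\nabla\mathcal E(x)\|\ge8\sqrt f$ if $m_2$ is large enough.

Suppose not; then $f>0$. The vector
\[
g_{ij}=\nabla f_{ij}(x)=-4\sum_{s\in\cN_{ij}}\exp_x^{-1}(sx)
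\]
has norm at most $8\sqrt f$. If $s\in\cN_{34}$ then $f_{12}(sx)=f_{12}(x)$, so $\la g_{12},\exp_x^{-1}(sx)\ra\le0$ by convexity. Thus $\la g_{12},g_{34}\ra\ge0$, and Lemma \ref{l:sym} applies to the vectors $g_{ij}/(8\sqrt f)$. For $P_t=P(J,i,K)$ define
\[
\psi=\avg_{k\in K}f_{ik}+\avg_{j\in J}f_{ji}+m^{-3/2}\Big(\sum_{a\ne b\in J}f_{ab}+\sum_{a\ne b\in K}f_{ab}\Big).
\]
Parts (2) and (3) of the lemma give $\|\nabla\psi(x)\|^2\lesssim f/m$.

Write $X=X'\times X''$, where $X'$ is the product of the factors indexed by $\Omega_t$. The group $P_t$ preserves this splitting, so $\psi$ is the sum of a function $\psi'$ on $X'$ and a function on $X''$, and likewise for each term of $\psi$. Let $x'$ be the component of $x$ in $X'$, let $y\in X'$ be the nearest point to $x'$ that is fixed by $P_t$, and let $v=\exp_y^{-1}(x')$. Then $v$ is orthogonal to the $P_t$-fixed vectors in $T_yX'$. Since $\exp_y$ is equivariant and does not decrease distances, $\|sv-v\|\le d(x',sx')$ for $s\in P_t$. Proposition \ref{p:gap} and the Spectral Gap Theorem therefore give
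\[
\|v\|^2\lesssim m^{1/2}\psi'(x').
\]
As $\psi'$ is convex and vanishes at $y$, we also have $\psi'(x')\le\|\nabla\psi'(x')\|\,\|v\|$. Hence
\[
\psi'(x')\lesssim m^{1/2}\|\nabla\psi'(x')\|^2\le m^{1/2}\|\nabla\psi(x)\|^2\lesssim m^{-1/2}f .
\]

The even permutations of $J$ and of $K$ lie in $P_t$ and fix $x'$. So the terms in each of the two averages in $\psi'(x')$ are equal, and by admissibility $f'_{12}(x')\le\psi'(x')$. Since the $\Omega_t$ cover $\Omega$, summing over $t$ gives $f\lesssim m^{-1/2}f$. This is false for large $m$, and the claim is proved.

Now follow the downward gradient flow of $\mathcal E$ from a point fixed by the finite group $W_n$. Since $\mathcal E$ is $W_n$-invariant, the flow line consists of $W_n$-fixed points. Along it we have $\|\nabla\mathcal E\|\ge c\sqrt{\mathcal E}$ for some $c>0$. So $\mathcal E$ decays exponentially, and the flow line has finite length because $-\frac d{dt}\sqrt{\mathcal E}\ge\frac c2\|\nabla\mathcal E\|$. Its limit is fixed by $W_n$ and by all the Nielsen transformations.
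\end{proof}

\noindent\emph{Proof of Theorem \ref{t:had}.}
Take $k=2m_2+1$, so that $\Aut(F_k)$ contains an $m_2$-admissible subgroup, and apply Theorem \ref{t:prod} with a single factor.\qed

\medskip

\noindent\emph{Proof of Corollary \ref{c:neg}.}
Suppose that there is no fixed point in $X$. By Theorem \ref{t:had}, each group $\Aut(F_K)$ with $|K|=k$ has unbounded orbits, so its limit set $\Lambda_K\subset\partial X$ is non-empty. Such a group fixes at most one point of $\partial X$, since it has finite abelianisation and so would fix pointwise the geodesic joining two fixed points.

If $K$ and $K'$ are disjoint, then $\Aut(F_{K'})$ commutes with $\Aut(F_K)$ and so fixes $\Lambda_K$ pointwise. Hence each $\Lambda_K$ is a single point, and $\Lambda_K=\Lambda_{K'}$. For $n>2k$ the disjointness graph on $k$-element subsets is connected. So all the $\Aut(F_K)$ fix the same point of $\partial X$, and together they generate $\Aut(F_n)$.\qed

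\section{Right Nielsen transformations acting on the line}\label{s:line}

Let $E_n<\Aut(F_n)$ be the subgroup generated by $\Sigma_n$ and the $\rho_{ij}$.

\begin{proposition}\label{p:line}
There is an integer $m_3$ such that if $n\ge m_3$ and $E'<E_n$ has finite index, then every action of $E'$ on $\R$ by homeomorphisms commuting with $x\mapsto x+1$ has a fixed point. In particular, every homomorphism $E'\to\R$ is trivial.
\end{proposition}

\subsection{Heights}
Given such an action, induce it to an action of $E_n$ on a finite disjoint union of lines $\widetilde M=E_n\times_{E'}\R$. The quotient $M$ of $\widetilde M$ by the unit translation is a finite union of oriented circles.

A \emph{height} is a continuous function $p:\widetilde M\to\R$ that is non-decreasing on each line and satisfies $p(x+1)=p(x)+1$. Heights form a convex set, on which $E_n$ acts by $\g p=p\circ\g^{-1}$. Each height defines a measure $dp$ on $M$. A difference of heights is a continuous function of bounded variation on $M$, so the chain rule and integration by parts are available for such functions. All integrals are over $M$, and they are unchanged when an element of $E_n$ is applied to every function involved. Define
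\[
D(p,q)=\int(p-q)^2\,dp=\int(p-q)^2\,dq .
\]
The two integrals agree because $\int u^2\,du=0$. Note that $D(p,q)=0$ only if $p=q$. For $s\in E_n$ put $\Delta_s=s+s^{-1}-2$, and let $\Delta=\sum_{i\ne j}\Delta_{\rho_{ij}}$.

\begin{lemma}\label{l:calc}
Let $h,p,q,r$ be heights.
\begin{enumerate}
\item If $0<\e\le1$ then $\int(p-q)^2\,dr\le5\e^{-1}D(p,q)+\e^2D(p,r)$.
\item If $s,t\in E_n$ commute and $z=(s-1)(t-1)h$, then
\[
\int\Delta_sh\,\Delta_th\,dh=\frac12\int z^2\,d(sh+th)=4D\Big(\frac{sh+th}2,\frac{h+sth}2\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $u=q-p$ and $v=r-p$. Let $F(u,v)=\max\{u^2-\e^2v^2,0\}$. Then
\[
\int u^2\,dr\le\e^2D(p,r)+\int F\,dp+\int F\,dv ,
\]
and $\int F\,dp\le D(p,q)$. The function $G(u,v)=\int_0^vF(u,t)\,dt$ is $C^1$, with $|\partial_uG|\le2u^2/\e$. Since $\int dG=0$,
\[
\int F\,dv=-\int\partial_uG\,du\le\frac2\e\int u^2\,d(p+q)=\frac4\e D(p,q).
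\]

(2) Put $u=sh-h$ and $v=th-h$, so that $sth=h+u+v+z$. Expand the left side into four terms $\int(s^{\pm1}h-h)(t^{\pm1}h-h)\,dh$, and translate these by $1$, $s$, $t$ and $st$ so as to remove the inverses. The result is the integral of
\[
uv\,dh-u(v+z)\,d(sh)-v(u+z)\,d(th)+(u+z)(v+z)\,d(sth).
\]
This form equals $\frac12z^2\,d(sh+th)+d\big(uvz+\frac12(u+v)z^2+\frac13z^3\big)$.
\end{proof}

Part (1) and the triangle inequality in $L^2(dr)$ give
\begin{equation}\label{e:tri}
\sqrt{D(q,r)}\le(1+\e)\sqrt{D(p,r)}+\sqrt{5\e^{-1}D(p,q)} .
\end{equation}

\begin{lemma}\label{l:harm}
If $n$ exceeds an absolute constant, then every $\Sigma_n$-invariant height $h$ with $\Delta h=0$ is $E_n$-invariant.
\end{lemma}

We first deduce the proposition from this lemma.

\medskip
\noindent\emph{Proof of Proposition \ref{p:line}.}
Suppose first that $E'$ acts by translations or has no finite orbit in $\R/\Z$. We claim that there is a $\Sigma_n$-invariant measure $\nu$ on $M$, without atoms and of mass $1$ on each circle, such that $\Delta\nu=0$. In the first case take Lebesgue measure. In the second, the Markov--Kakutani theorem provides a measure with all these properties except possibly the absence of atoms. If there were atoms, those of greatest mass would form a finite $E_n$-invariant set, contrary to hypothesis.

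Write $\nu=dh$ for a height $h$. Then $\Delta h$ is locally constant. On each orbit of circles under the group generated by the $\rho_{ij}$, and for $s=\rho_{ij}$, we have $\int\Delta_sh\,dh=-\int(sh-h)\,d(sh-h)=0$. So $\Delta h$ has sum zero over each orbit, and therefore lies in the image of $\Delta$ acting on locally constant functions. By adding a locally constant function to $h$ and averaging over $\Sigma_n$, we obtain a height to which Lemma \ref{l:harm} applies. Its level sets in $\R$ are compact and $E'$-invariant, so $E'$ has a fixed point.

We have shown that every homomorphism $E'\to\R$ is trivial, and that in every action there is a finite orbit in $\R/\Z$. The preimage of this orbit in $\R$ is order-isomorphic to $\Z$. The group $E'$ acts on it by shifts, hence trivially.\qed

\subsection{Proof of Lemma \ref{l:harm}}
Suppose that there are counterexamples for arbitrarily large $n$. In each of them, multiply all integrals by a constant so that $D(h,\rho_{ij}^{\pm1}h)=1$. From now on every object is a sequence indexed by these values of $n$, and limits are taken as $n\to\infty$.

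A \emph{bounded word} is a product of boundedly many $\rho_{ij}^{\pm1}$. A \emph{bounded height} is one of the form $Th$, where $T$ is a convex combination of words of uniformly bounded length. Let $V$ be the linear span of the differences of bounded heights, and write $\|u\|_p^2=\int u^2\,dp$. By \eqref{e:tri}, Lemma \ref{l:calc}(1) and convexity, $\|u\|_p$ is bounded whenever $u\in V$ and $p$ is a bounded height. We write $u\approx0$ if $\|u\|_p\to0$ for \emph{every} bounded height $p$, and $u\approx u'$ if $u-u'\approx0$. The following rules hold.

\begin{enumerate}
\item[(a)] If $p,q$ are bounded heights and $\|p-q\|_p\to0$, then $p\approx q$.
\item[(b)] If $u\approx0$ and $T$ is as above, then $Tu\approx0$.
\item[(c)] If $u\approx0$, $v,w\in V$ and $p$ is a bounded height, then $\int uv\,dp$, $\int uv\,dw$ and $\int vw\,du$ tend to $0$.
\end{enumerate}
Rule (a) follows from Lemma \ref{l:calc}(1), and (b) from convexity. Rule (c) follows from the Cauchy--Schwarz inequality and integration by parts. Indices are allowed to vary with $n$, so a relation $u\approx0$ that holds for all choices of indices holds uniformly and can be averaged.

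\medskip
\noindent\emph{Step 1: Disjoint words do not interact.}
Let $g_{ij}=\Delta_{\rho_{ij}}h\in L^2(dh)$. By Lemma \ref{l:calc}(2), the vectors $g_{ij}/2$ satisfy the hypotheses of Lemma \ref{l:sym}. So $\la g_{12},g_{34}\ra\to0$, and then Lemma \ref{l:calc}(2) and (a) give $(\rho_{12}-1)(\rho_{34}-1)h\approx0$. By symmetry and (b), it follows that
\begin{equation}\label{e:disj}
(\g-1)(\delta-1)h\approx0
\end{equation}
whenever $\g$ and $\delta$ are bounded words involving disjoint sets of indices. Put $\tau_j=\rho_{j1}^{-1}$ and define
\[
A=\avg_{k\ne1}\tfrac12(\rho_{1k}+\rho_{1k}^{-1}),\qquad B=\avg_{j\ne1}\tau_j,\qquad B'=\avg_{j\ne1}\tau_j^{-1}.
\]
Let $Q=\frac14(2A+B+B')$. Lemma \ref{l:sym}(3) and (a) give $Qh\approx h$. The next three steps show that $Ah\approx h$.

\medskip
\noindent\emph{Step 2: $ABh\approx BAh$.}
Put $p=BAh$ and $y=ABh-p$. Both are invariant under the permutations that fix $1$. If $\delta$ is a bounded word not involving the index $1$, then all but a proportion $O(1/n)$ of the words in $AB$ and $BA$ are disjoint from $\delta$. So \eqref{e:disj} gives
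\begin{equation}\label{e:far}
\delta y\approx y\qquad\text{and}\qquad\delta(p-h)\approx p-h .
\end{equation}
For $e=\pm1$ let $s=\rho_{13}^e$ and $r=\rho_{23}^{-e}$. By \eqref{e:conj} we have $s\tau_2=r\tau_2s$. Put $w=\tau_2sh-p$ and $c=r^{-1}p-p$. By symmetry,
\[
\|y\|_p^2=\avg_{e=\pm1}\int y\,\big((rw-w)+(rp-p)\big)\,dp+o(1).
\]
Translating by $r^{-1}$ and using $r^{-1}y\approx y$, we find that
\begin{align*}
\int y\,(rw-w)\,dp&=\int yw\,dc+o(1),\\
\int y\,\big((rp-p)+(r^{-1}p-p)\big)\,dp&=-\int yc\,dc+o(1).
\end{align*}
By (a), it therefore suffices to show that $\int yv\,dc\to0$ for $v\in\{w,c\}$.

Fix an integer $l$. For $1\le a\le l$, let $r_a,c_a,v_a$ be obtained from $r,c,v$ by replacing the indices $(2,3)$ with $(2a,2a+1)$. By \eqref{e:disj} and \eqref{e:far}, we have $r_bc_a\approx c_a$ and $r_bv_a\approx v_a$ for $b\ne a$. For $\sigma\in\{\pm1\}^l$ let $p_\sigma=\big(\prod_{\sigma_a=1}r_a^{-1}\big)p$, and let $\bar p$ be the average of the $p_\sigma$. Then
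\[
p_\sigma\approx\bar p+\frac12\sum_a\sigma_ac_a .
\]
Up to $o(1)$, the norm $\|y\|_{p_\sigma}$ equals $\|y\|_p$, and $\|v_a\|_{p_\sigma}$ equals $\|v\|_p$ or $\|rv\|_p$. So $\|y\|^2_{\bar p}$ and $\|v_a\|^2_{\bar p}$ are at most $C+o(1)$, with $C$ independent of $l$. Each $dp_\sigma$ is a positive measure, so for any fixed $\theta\in\R$,
\[
0\le\avg_\sigma\int\Big(\theta y+\sum_a\sigma_av_a\Big)^2dp_\sigma\le C(\theta^2+l)+\theta\, l\int yv\,dc+o(1).
\]
Taking $\theta=\pm\sqrt l$ gives $\limsup|\int yv\,dc|\le2C/\sqrt l$. As $l$ is arbitrary, the step is complete.

\medskip
\noindent\emph{Step 3: If $\beta=Bh-h$ then $\tau_j\beta\approx\beta$.}
The operators $B$ and $B'$ commute, so Step 2 gives $QBh\approx BQh\approx Bh$. Hence $Q\beta\approx\beta$. Let $s$ be a random generator with the symmetric law that defines $Q$. By (c),
\[
\E\|s\beta-\beta\|_h^2=\int\beta^2\,d(Qh)+\int\beta^2\,dh-2\int\beta\,Q\beta\,dh\ \to\ 0 .
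\]
Put $u=\tau_j\beta-\beta$. By symmetry, the terms $s=\tau_j$ and $s=\tau_j^{-1}$ show that $\|u\|_h\to0$ and $\|u\|_{\tau_jh}\to0$. Also $\|u\|_{Bh}^2\le4\|u\|^2_{Qh}=4\|u\|_h^2+o(1)$. Since $u=(\tau_jBh+h)-(\tau_jh+Bh)$, rule (a) gives $u\approx0$.

\medskip
\noindent\emph{Step 4: $(\tau_2-1)(\tau_3-1)h\approx0$ and $Ah\approx h$.}
Taking $\e=(1+D(h,r))^{-1/3}$ in Lemma \ref{l:calc}(1) shows that for every height $r$,
\begin{equation}\label{e:third}
\|\tau_jh-h\|_r^2\le6\,(1+D(h,r))^{1/3}.
\end{equation}
Let $\g_l=\tau_{j_1}\cdots\tau_{j_l}$, where the $j_a$ are independent and uniform in $\{2,\dots,n\}$, and let $d_l=\limsup\E D(h,\g_lh)$. We have
\[
\g_lh-h=\sum_{a=1}^l\g_{a-1}\beta+\sum_{a=1}^l\g_{a-1}(\tau_{j_a}h-Bh).
\]
The first sum is $\approx l\beta$ by Step 3. The terms of the second are martingale differences in $L^2(dh)$. The $a$-th has mean square at most $\E\|\g_{a-1}(\tau_{j_a}h-h)\|_h^2$, which we estimate by \eqref{e:third} with $r=\g_{a-1}^{-1}h$. Thus $d_l\lesssim l^2+\sum_{a<l}(1+d_a)^{1/3}$, and hence $d_l\lesssim l^2$.

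Now consider the random vector $\xi=\g_l(\tau_2-1)h$ in $L^2(d(\tau_2h))$. By \eqref{e:third} with $r=\g_l^{-1}\tau_2h$, together with \eqref{e:tri},
\[
\limsup\E\|\xi\|_{\tau_2h}^2\lesssim(1+d_l)^{1/3}\lesssim l^{2/3}.
\]
The $\tau_j$ commute, and $(B-1)(\tau_2-1)h=(\tau_2-1)\beta\approx0$. So
\[
\E(\xi\mid j_a)-\E\xi=(\tau_{j_a}-B)B^{l-1}(\tau_2-1)h\approx(\tau_{j_a}-1)(\tau_2-1)h .
\]
As $a$ varies, the left sides are the projections of $\xi$ to $l$ mutually orthogonal subspaces. Writing $z=(\tau_2-1)(\tau_3-1)h$, we obtain from Bessel's inequality
\[
l\,\limsup\|z\|^2_{\tau_2h}\lesssim l^{2/3}.
\]
Since $l$ is arbitrary, $\|z\|_{\tau_2h}\to0$, and by symmetry $\|z\|_{\tau_3h}\to0$. Rule (a) gives $z\approx0$, and Lemma \ref{l:calc}(2) gives $\la g_{21},g_{31}\ra\to0$. Hence $\|\avg_jg_{j1}\|_h\to0$, so $\frac12(B+B')h\approx h$. Since $Qh\approx h$, we conclude that $Ah\approx h$.

\medskip
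\noindent\emph{Step 5: Two conjugate random walks.}
Let $x$ be uniform in $\{a_3^{\pm1},\dots,a_n^{\pm1}\}$, and consider the random automorphisms $s=R_1(x)$ and $s'=R_1(x)R_2(x)$. By Step 4 and symmetry,
\[
s'h-h\approx(R_1(x)h-h)+(R_2(x)h-h),
\]
and $\E\,sh\approx h\approx\E\,s'h$. For fixed $x$, the $n-1$ unit vectors $R_j(x)h-h\in L^2(dh)$ have a common mutual inner product, which is at least $-1/(n-2)$. So $D(h,s'h)\ge2-o(1)$, whereas $D(h,sh)=1$.

Let $t$ be a copy of $s$ and let $\g$ be a product of $l-1$ further independent copies. Expand the square of $\g th-h=(\g h-h)+\g(th-h)$ in $L^2(dh)$. The cross term has expectation $o(1)$ because $\E\,th\approx h$. The last term contributes $\E\|th-h\|^2_{\g^{-1}h}$, which is $\E D(h,th)+o(1)$ because $\E\,\g^{-1}h\approx h$. The same reasoning applies to $s'$. By induction, if $w$ is a product of $l$ independent copies of $x$, then
\[
\E D(h,R_1(w)h)=l+o(1),\qquad\E D(h,R_1(w)R_2(w)h)\ge2l-o(1).
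\]
But \eqref{e:diag} shows that $D(h,R_1(w)R_2(w)h)=D(\rho_{21}h,R_1(w)\rho_{21}h)$. Two applications of \eqref{e:tri} with $\e=1/10$ now give $\sqrt{2l}\le1.21\sqrt l+C$ for an absolute constant $C$. This is false for large $l$.\qed

\section{Homomorphisms from $\Aut(F_n)$ to mapping class groups}

We return to the setting of Section \ref{s:trivial}. Thus $S$ is closed of genus at least $2$, the subgroup $\G\lhd\Aut(F_n)$ has finite index, and $\phi:\G\to\Mod_3(S)$ is a homomorphism.

We need the following facts from Ivanov's reduction theory \cite[Chapters 1 and 7]{Iv}. An element of $\Mod_3(S)$ that preserves a multicurve $\sigma$ preserves each of its curves and each component $Y$ of $S\smallsetminus\sigma$. The mapping class that it induces on the punctured surface $Y$ is trivial or has infinite order. If all the induced classes are trivial, the element is a multi-twist in $\sigma$. Every subgroup $H<\Mod_3(S)$ has a canonical, possibly empty, invariant multicurve $\sigma$ for which each induced group $H_Y$ is trivial, is infinite cyclic, or contains two independent pseudo-Anosov classes.

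\begin{proposition}\label{p:dich}
Suppose that $m_3\le|I|\le n-4$ and $n\notin I$. Then either $G_I^\phi$ is trivial, or else $\Phi(J,I)^\phi$ is abelian for every $J$ disjoint from $I+n$.
\end{proposition}

\begin{proof}
Assume that $G_I^\phi\ne1$. Let $E<\Aut(F_{I+n})$ be the group generated by the permutations of $I+n$ and the right Nielsen transformations, and let $H=E^\phi$.

We first show that $H\ne1$. For $i\in I$, the element $\rho_{in}\rho_{ni}^{-1}(i\ n)$ of $E$ sends $a_i$ to $a_i^{-1}$ and $a_n$ to $a_ia_n$. So the intersection of $E$ with $L_n(F_I)\rtimes\Aut(F_I)$ projects onto $\Aut(F_I)$. Take $\g\in G_I\cap\G$ with $\phi(\g)\ne1$ and lift it to an element $e$ of this intersection. Choose $p\ge1$ with $e^p\in\G$. Then $e^p\g^{-p}\in L_n(F_I)\cap\G$, so Proposition \ref{p:R} gives $\phi(e^p)=\phi(\g)^p\ne1$.

Let $\sigma$ be the canonical multicurve of $H$. By Proposition \ref{p:line}, $H$ does not map onto $\Z$. So no $H_Y$ is infinite cyclic, and not all of the $H_Y$ are trivial. We claim that none is trivial.

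Suppose otherwise. Then some curve $b$ of $\sigma$ lies between components $Y$ and $Y'$ with $H_Y\ne1$ and $H_{Y'}=1$. Take a basepoint on $b$. Each element of $H$ is represented by an automorphism of $\pi_1S$ that is the identity on $\pi_1Y'$. This automorphism is unique, because $\pi_1Y'$ has trivial centralizer. It fixes $b$ and therefore preserves $\pi_1Y$, as one sees in the tree dual to $\sigma$. We have thus lifted $H\to H_Y$ to an action of $H$ on $\pi_1Y$ that fixes $b$.

Give $Y$ a complete hyperbolic metric of finite area, with $b$ acting on the upper half-plane as $z\mapsto z+1$. Then $H$ acts on the boundary line $\R$ by homeomorphisms that commute with $x\mapsto x+1$. By Proposition \ref{p:line} there is a fixed point $x_0$. Let $Z\subset\R$ be the set of feet of those vertical geodesics whose images in $Y$ are simple. This set is closed, non-empty, periodic and $H$-invariant, so $H$ fixes the least point of $Z\cap[x_0,\infty)$.

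Thus $H_Y$ preserves a simple geodesic $\ell$ in $Y$. Either $\ell$ is an arc between cusps, or its closure contains a finite, non-zero number of compact minimal laminations \cite[Section 4.2]{CEG}. So a finite-index subgroup of $H_Y$ preserves an essential arc or a compact minimal lamination. A pseudo-Anosov class preserves no essential arc, and it preserves no such lamination other than its stable and unstable ones. Since $H_Y$ contains two independent pseudo-Anosov classes, this is a contradiction, and the claim is proved.

Any element of $\Mod_3(S)$ that centralizes $H$ preserves $\sigma$. On each $Y$ it induces a class that commutes with two independent pseudo-Anosov classes, and which therefore has finite order and is trivial. So the centralizer of $H$ in $\Mod_3(S)$ consists of multi-twists in $\sigma$ and is abelian. By Corollary \ref{c:commute} it contains $\Phi(J,I+n)^\phi$, and hence $\Phi(J,I)^\phi$.
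\end{proof}

Fix $m=\max\{m_2,m_3\}$ and put $n_0=4m+3$. For $n\ge n_0$, choose disjoint $m$-element subsets $J_1,J_2,K_1,K_2$ of $\{3,\dots,n-1\}$. Let $P_1,\dots,P_6$ be the groups
\[
P(J_1+1,\,2,\,K),\qquad P(J_1,\,1,\,K+2),\qquad P(J_2,\,1,\,K+2),
\]
where $K\in\{K_1,K_2\}$. All of them are $m$-admissible.

\begin{lemma}\label{l:six}
For every homomorphism $\phi:\G\to\Mod_3(S)$, at least one of $P_1^\phi,\dots,P_6^\phi$ is trivial.
\end{lemma}

\begin{proof}
Call $I$ \emph{inert} if $G_I^\phi=1$. We use the following criterion for a group $P=P(J,i,K)$ in the list: if $K$ is inert and $\Phi(J,K+i)^\phi$ is abelian, then $P^\phi=1$. To see this, intersect each factor in \eqref{e:P} with $\G$. The product of these intersections is a subgroup of finite index in $P$, and by Proposition \ref{p:R} its image is abelian. Since $P$ has property (T), the group $P^\phi$ is finite, hence trivial.

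If $K_1$ is not inert, then $G_{K_2}^\phi$ is abelian by Proposition \ref{p:dich}, hence trivial by property (T). So we can choose $K\in\{K_1,K_2\}$ to be inert. Put $I=K\cup\{1,2\}$. There are three cases.

If $K+2$ is not inert, then $\Phi(J_1+1,K+2)^\phi$ is abelian, and the criterion applies to $P(J_1+1,2,K)$.

If $I\cup J_1$ is inert, then $P(J_1,1,K+2)$ has trivial image, because it is contained in $G_{I\cup J_1}$.

In the remaining case $K+2$ is inert and $I\cup J_1$ is not. Then $\Phi(J_2,I\cup J_1)^\phi$ is abelian, hence so is its subgroup $\Phi(J_2,I)^\phi$, and the criterion applies to $P(J_2,1,K+2)$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{t:main}.}
By taking preimages we may assume that $\G<\Aut(F_n)$, and we are free to pass to subgroups of finite index. These all have property (T).

Let $\bar S$ be the closed surface obtained from $S$ by capping boundary components and filling in punctures. By the capping and Birman exact sequences \cite{FMg}, the kernel of $\Mod(S)\to\Mod(\bar S)$ is an iterated extension of finite, abelian, free and surface groups. Any homomorphism to it from a group with property (T) has finite image. The same is true of $\Mod(\bar S)$ in genus $0$ and $1$. So we may assume that $S$ is closed of genus $g\ge2$, that $\G$ is normal, and that the given homomorphism $\phi$ takes values in $\Mod_3(S)$.

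The group $\Mod(S)$ acts through ${\rm Sp}(2g,\Z)$ on the Siegel upper half-space $\mathfrak H_g$, which is a Hadamard manifold. Consider the induced action of $\Aut(F_n)$ on the product of copies of $\mathfrak H_g$ indexed by $\Omega=\Aut(F_n)/\G$. Let $\Omega_t$ be the set of cosets $\g\G$ for which $\phi_\g(P_t\cap\G)=1$. This set is $P_t$-invariant. The group $P_t$ acts on the corresponding product through the finite group $P_t/(P_t\cap\G)$, so it fixes a point there. By Lemma \ref{l:six}, applied to each $\phi_\g$, the sets $\Omega_t$ cover $\Omega$.

Theorem \ref{t:prod} now provides a fixed point for $\Aut(F_n)$. In particular $\phi(\G)$ fixes a point of $\mathfrak H_g$, so its image in ${\rm Sp}(2g,\Z)$ is finite. The congruence subgroup of level $3$ is torsion-free, so $\phi(\G)$ lies in the Torelli group. The Torelli group is residually torsion-free nilpotent \cite{BL}, and therefore each of its non-trivial finitely generated subgroups maps onto $\Z$. Since $\G$ has property (T), we conclude that $\phi(\G)$ is trivial.\qed

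\end{document}
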